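\documentclass[final,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hu}{\mathcal{H}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}

\begin{document}
\title{Denser Polynomial-Time Sphere Packings Based on Product Constructions over the Leech Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The problem of constructing dense sphere packings in deterministic polynomial time is considered. The best densities known in dimension $n$, due to Litsyn and Tsfasman (1987), are about $2^{-2.30n}$ for lattices and $2^{-1.31n}$ for arbitrary packings. A construction of lattices is proposed which has density at least $2^{-1.247n}$ in infinitely many dimensions and at least $2^{-1.283n}$ in every large dimension. Both records are thus improved by a single family. The construction uses the Chinese Remainder Theorem to attach algebraic-geometry codes of different characteristics to a power of the Leech lattice. A multistage decoder is also given, which runs in polynomial time and reaches a radius within a constant factor of Minkowski's upper bound. The density $2^{-n}$ of the Minkowski--Hlawka theorem is not attained.
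\end{abstract}

\section{Introduction}

By the Minkowski--Hlawka theorem, $\R^n$ admits a lattice packing of spheres with density at least $2^{-n}$. Later improvements, such as that of Klartag \cite{klartag}, gain polynomial factors. These are existence results. Their effective versions search a very large family of lattices; for example, the one in \cite{GZ} takes time $\exp(O(n\log n))$. How dense a packing can be if it must be written down in polynomial time is a classical question \cite[Ch.~1]{CS}, and here the known answers are exponentially worse.

In \cite{LT}, Litsyn and Tsfasman combined multilevel constructions with algebraic-geometry (AG) codes. They obtained polynomial-time non-lattice packings of density about $2^{-1.31n}$, but for lattices only $2^{-2.30n}$ (see also \cite{TV}, \cite{SB}). Some better exponents are known when the running time is not restricted. The multiplicative lattices of Rosenbloom and Tsfasman \cite{RT} reach $2^{-1.39n}$. They are defined by relations in generalized Jacobians, which we do not know how to compute efficiently. Xing \cite{xing} and Cheng \cite{cheng} gave non-lattice packings, the best of density about $2^{-1.265n}$, from codes on the Gilbert--Varshamov bound.

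A multilevel construction of this kind needs about $\log n$ levels. An AG code has more redundancy than the Singleton bound requires, by an amount governed by the genus of its curve. If all levels use one alphabet, this excess is paid about $\log n$ times and the exponent diverges. A non-lattice packing may simply switch to other codes at the deeper levels. A lattice has less freedom, because Constructions D and E \cite{BS}, \cite{BCS} require the codes to be nested.

In their work on compute-and-forward, Huang, Narayanan, and Tunali \cite{HNT} introduced the product construction, in which the levels belong to distinct primes. The Chinese Remainder Theorem then produces a lattice from any choice of linear codes. In this paper, we apply that idea to the packing problem. The Leech lattice has, for every prime $p$, a similar sublattice of index $p^{12}$. We place an AG code over $\F_{p^{12}}$ on each of these quotients. The excess redundancy at $p$ is $O(p^{-5})$ per symbol, so its total cost converges. Nesting is needed only at the primes $2$ and $3$, which we use more than once.

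The resulting lattices have density at least $2^{-1.247n}$ in infinitely many dimensions, which exceeds the densities of all the constructions in \cite{LT}, \cite{RT}, \cite{xing}, \cite{cheng}. For polynomial-time lattices, the gap to the Minkowski--Hlawka exponent drops from $1.30$ to $0.247$. We do not close this gap. The lattices can also be decoded one level at a time, up to a radius within a constant factor of Minkowski's upper bound. For the lattices of Ducas and Pierrot \cite{DP}, Mook and Peikert \cite{MP}, and Kirshanova and Malygina \cite{KM}, the proven factor grows with $n$.

\subsection{Organization}
Section~\ref{sec:problem} states the problem, and Section~\ref{sec:prelim} collects the background. The proposed construction is described and compared with earlier ones in Section~\ref{sec:const}. Its density is computed in Section~\ref{sec:pack}, and its decoder is given in Section~\ref{sec:dec}. Section~\ref{sec:num} compares several choices of primes, and Section~\ref{sec:concl} concludes. Two proofs are deferred to the appendices.

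\subsection{Notations}
We write $\F_q$ for the field with $q$ elements, $\ln$ for the natural logarithm, and $[A:B]$ for the index of a subgroup. Vectors are in boldface and $\|\cdot\|$ is the Euclidean norm. The \textit{redundancy} of a linear code is its length minus its dimension. The volume of the unit ball in $\R^n$ is $V_n$, so that $V_n^{2/n}=(1+o(1))2\pi e/n$.

\section{Problem Statement}\label{sec:problem}
Let $\Lambda\subset\R^n$ be a lattice of full rank. We denote its covolume by $\Vol(\Lambda)$ and the least squared length of its nonzero vectors by $\mu(\Lambda)$.

\begin{define}[Density exponent]
The packing density and the density exponent of $\Lambda$ are
\begin{equation}\label{eqn:density}
\Delta(\Lambda)=\frac{V_n\,(\mu(\Lambda)/4)^{n/2}}{\Vol(\Lambda)},\qquad E(\Lambda)=-\frac1n\log_2\Delta(\Lambda).
\end{equation}
\end{define}

\begin{define}[Polynomial-time family]
A family of lattices $\Lambda_n\subset\R^n$ is \textit{polynomial-time} if a deterministic algorithm, given $n$, outputs an integer Gram matrix of $\Lambda_n$ in time $n^{O(1)}$.
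\end{define}

The problem is to find a polynomial-time family whose density exponent is as small as possible when $n\to\infty$. As in the earlier work, the dimension may run through a subsequence. We also give a bound for all large $n$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Leech Lattice}
Let $\Hu$ be the ring of Hurwitz quaternions. For $\alpha\in\Hu$, both $|\alpha|^2=\alpha\bar\alpha$ and $\alpha+\bar\alpha$ are integers, and $[\Hu:\alpha\Hu]=|\alpha|^4$ if $\alpha\ne0$. Every right ideal of $\Hu$ is principal. For each prime $p$, the four-square theorem gives an element $\phi_p\in\Hu$ with $|\phi_p|^2=p$, which we fix. The following quaternionic description of the Leech lattice is classical \cite{tits}, \cite{wilson}.

\begin{lemma}\label{lma:leech}
The Leech lattice $\Gamma\subset\R^{24}$ is integral, with $\Vol(\Gamma)=1$ and $\mu(\Gamma)=4$. It is a left $\Hu$-module in which $\|\alpha\bx\|=|\alpha|\,\|\bx\|$ for all $\alpha\in\Hu$ and $\bx\in\Gamma$.
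\end{lemma}

Hence, for $\alpha\neq0$, the sublattice $\alpha\Gamma$ has index $|\alpha|^{24}$ and minimum $4|\alpha|^2$. Since $p\Gamma=\phi_p\bar\phi_p\Gamma\subseteq\phi_p\Gamma$, the quotient $\Gamma/\phi_p\Gamma$ is a $12$-dimensional vector space over $\F_p$. We identify it with $\F_{p^{12}}$ by an arbitrary $\F_p$-linear bijection.

\subsection{Algebra}
We use the Chinese Remainder Theorem in the following form. If subgroups $A_1,\ldots,A_k$ of an Abelian group $A$ have pairwise coprime finite indices, then
\begin{equation}\label{eqn:crt}
A\big/\textstyle\bigcap_i A_i\;\cong\;A/A_1\times\cdots\times A/A_k .
\end{equation}
Indeed, the natural map is injective, and the order of its image is divisible by each $[A:A_i]$.

\begin{lemma}\label{lma:similar}
Let $\alpha_1,\ldots,\alpha_k\in\Hu$ be nonzero, with the integers $|\alpha_i|^2$ pairwise coprime, and let $t=\prod_i|\alpha_i|^2$. Then $\mu\left(\bigcap_i\alpha_i\Gamma\right)=4t$.
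\end{lemma}
\begin{IEEEproof}
By \eqref{eqn:crt}, the right ideal $\bigcap_i\alpha_i\Hu$ has index $t^2$. It therefore equals $\beta\Hu$ with $|\beta|^2=t$. As $\beta\in\alpha_i\Hu$ for each $i$, one has $\beta\Gamma\subseteq\bigcap_i\alpha_i\Gamma$. By \eqref{eqn:crt} again, both sides have index $t^{12}$ in $\Gamma$, so they are equal.
\end{IEEEproof}

\subsection{Algebraic-Geometry Codes}
The codes at different primes must have a common length $N$. Let $\gamma_p(N)$ be the least power of $p$ such that $(p^6-1)\gamma_p(N)\ge N$. For $N\geq p^{12}$, one has
\begin{equation}\label{eqn:gamma}
\frac{1}{p^6-1}\le\frac{\gamma_p(N)}{N}<\frac{p}{p^6-1}.
\end{equation}

\begin{lemma}\label{lma:AG}
Let $p$ be a prime and $N\ge p^{12}$. There are linear codes $C_p(1)\supseteq C_p(2)\supseteq\cdots\supseteq C_p(N)$ of length $N$ over $\F_{p^{12}}$ such that $C_p(D)$ has minimum distance at least $D$ and redundancy at most $D-1+\gamma_p(N)$. In deterministic time $N^{O(1)}$, uniformly in $p$, one can compute generator matrices of these codes and correct $\tau$ errors and $\epsilon$ erasures in $C_p(D)$ whenever $2\tau+\epsilon<D$.
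\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{apx:AG}, where the lemma is deduced from published results on the Garcia--Stichtenoth tower.
\end{IEEEproof}

\section{Proposed Product Construction over the Leech Lattice}\label{sec:const}
Let $M=\Gamma^N\subset\R^{24N}$. We call the $N$ components of a vector in $M$ its \textit{blocks}. The ring $\Hu$ acts on each block, and $M/\phi_pM$ is identified with $\F_{p^{12}}^N$. We first treat a single prime.

\begin{lemma}\label{lma:local}
Let $\phi=\phi_p$, and let $C_0\subseteq\cdots\subseteq C_{h-1}$ be linear codes of length $N$ over $\F_{p^{12}}$ with redundancies $r_0,\ldots,r_{h-1}$. There is a lattice $K$ with $\phi^hM\subseteq K\subseteq M$ such that
\begin{enumerate}
\item[i)] $[M:K]=p^{12(r_0+\cdots+r_{h-1})}$,
\item[ii)] for $0\le i<h$, the map $\bx\mapsto\phi^{-i}\bx\bmod\phi M$ sends $K\cap\phi^iM$ onto $C_i$.
\end{enumerate}
Generators of $K$ can be computed from the codes in time polynomial in $N$, $p$, and $h$.
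\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{apx:local}. This is a version of Constructions D and E \cite{BS}, \cite{BCS}.
\end{IEEEproof}

The levels of our construction are assigned to the primes
\begin{equation}\label{eqn:seq}
(p_1,p_2,\ldots)=(2,2,2,2,3,3,5,7,11,13,\ldots),
\end{equation}
where every prime from $5$ on occurs once. Put $t_1=1$ and $t_{l+1}=p_lt_l$. Let $d$ be an integer with $N/2\le d\le N$, and let $L$ be the least integer with $t_{L+1}\ge d$. Then $L\le1+\log_2N$, and so $p_L=(\log N)^{O(1)}$. From now on, $N$ is large enough that $L\ge6$ and $N\ge p_L^{12}$. For a prime $p\le p_L$, let $h_p$ be the number of its occurrences in \eqref{eqn:seq}. The lattice is built in three steps.
\begin{enumerate}
\item For $l\in\{1,\ldots,L\}$, let $d_l=\lceil d/t_l\rceil$ and $C^l=C_{p_l}(d_l)$.
\item For each prime $p\le p_L$, the $h_p$ codes $C^l$ with $p_l=p$ increase with $l$. Apply Lemma~\ref{lma:local} to them to obtain a lattice $K_p$.
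\item Let $\Lambda(N,d)=\bigcap_{p\le p_L}K_p$.
\end{enumerate}

\begin{theorem}\label{thm:lattice}
The lattice $\Lambda=\Lambda(N,d)$ has dimension $n=24N$ and satisfies $\mu(\Lambda)\ge4d$ and
\begin{equation}\label{eqn:vol}
\ln\Vol(\Lambda)^{2/n}\le\frac{d}{N}\,A+G(N),
\end{equation}
where
\begin{equation}
A=\sum_{l=1}^\infty\frac{\ln p_l}{t_l},\qquad G(N)=\sum_{l=1}^L\frac{\gamma_{p_l}(N)}{N}\ln p_l .
\end{equation}
An integer Gram matrix of $\Lambda$ can be computed in deterministic time $N^{O(1)}$.
\end{theorem}
\begin{IEEEproof}
For $1\le l\le L+1$, let $i_p(l)$ be the number of indices $k<l$ with $p_k=p$, and define
\begin{equation}
\Gamma_l=\bigcap_{p\le p_L}\phi_p^{\,i_p(l)}\Gamma .
\end{equation}
Then $\Gamma=\Gamma_1\supset\cdots\supset\Gamma_{L+1}$, and Lemma~\ref{lma:similar} gives $\mu(\Gamma_l)=4t_l$. For $l\le L$ and $p=p_l$, define
\begin{equation}
\sigma_l:\Gamma_l\to\F_{p^{12}},\qquad\sigma_l(\bx)=\phi_p^{-i_p(l)}\bx\bmod\phi_p\Gamma .
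\end{equation}
This is a group homomorphism with kernel $\Gamma_{l+1}$. We apply it to $\Gamma_l^N$ block by block, and we claim that
\begin{equation}\label{eqn:level}
\sigma_l(\Lambda\cap\Gamma_l^N)=C^l .
\end{equation}

The inclusion $\subseteq$ follows from Lemma~\ref{lma:local}~ii). For the converse, choose integers $m_p$ with $m_p\equiv1\pmod{p^{h_p}}$ that are divisible by $q^{h_q}$ for every other prime $q\le p_L$. Since $q^{h_q}M\subseteq\phi_q^{h_q}M\subseteq K_q$, one has $m_pK_p\subseteq\Lambda$. Let $\bc\in C^l$, and let $\bx\in K_p\cap\phi_p^{i_p(l)}M$ be a preimage of $\bc$ given by Lemma~\ref{lma:local}~ii). Then $m_p\bx\in\Lambda\cap\Gamma_l^N$ and $\sigma_l(m_p\bx)=\bc$. This proves \eqref{eqn:level}.

Now let $\bx\in\Lambda$ be nonzero, and take the largest $l\le L+1$ with $\bx\in\Gamma_l^N$. If $l=L+1$, then $\|\bx\|^2\ge4t_{L+1}\ge4d$. Otherwise, $\sigma_l(\bx)$ is a nonzero codeword of $C^l$. At least $d_l$ blocks of $\bx$ are then nonzero vectors of $\Gamma_l$, and so $\|\bx\|^2\ge4t_ld_l\ge4d$.

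Next, let $r_l$ be the redundancy of $C^l$. One has
\begin{equation}
\Vol(\Lambda)=[M:\Lambda]\overset{(a)}{=}\prod_p[M:K_p]\overset{(b)}{=}\prod_{l=1}^Lp_l^{12r_l},
\end{equation}
where (a) is \eqref{eqn:crt} and (b) is Lemma~\ref{lma:local}~i). Thus $\ln\Vol(\Lambda)^{2/n}=\frac1N\sum_lr_l\ln p_l$. By Lemma~\ref{lma:AG}, $r_l\le d_l-1+\gamma_{p_l}(N)\le d/t_l+\gamma_{p_l}(N)$, which gives \eqref{eqn:vol}.

Finally, $\sum_pm_p\equiv1\pmod{t_{L+1}}$ and $t_{L+1}M\subseteq\Lambda$. Hence
\begin{equation}
\Lambda=t_{L+1}M+\sum_{p\le p_L}m_pK_p .
\end{equation}
We may take $0\le m_p<t_{L+1}<p_LN$. Each $\phi_p$ is found by exhaustive search, and the Gram matrix of $\Gamma$ and the action of $\Hu$ on it are fixed data. We thus obtain, in polynomial time, generators of $\Lambda$ with integer coordinates in a basis of $M$. A Hermite normal form computation \cite{KB} yields a basis, and hence a Gram matrix.
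\end{IEEEproof}

\subsection{Comparison with Construction E and the Original Product Construction}
The distance bound above is the usual one for generalized concatenation. The Leech lattice was already used as an inner lattice by Bos, Conway, and Sloane \cite{BCS}, and AG outer codes by Litsyn and Tsfasman \cite{LT}. The gain comes from the choice of the chain. If every $p_l$ were $2$, then \eqref{eqn:gamma} would give $G(N)\ge L\ln2/63$, which is unbounded. With \eqref{eqn:seq}, all the levels after the sixth contribute less than $0.0007$ to $G(N)$. Their codes come from unrelated curves, and no compatibility between them is needed.

The product construction of \cite{HNT} starts from $\Z$, $\Z[i]$, or $\Z[\omega]$, and it has been extended to $\Hu$ in \cite{SCL}. Those works are concerned with random noise and decoding complexity. Here the base is the $\Hu$-module $\Gamma$, which is both dense and of high enough rank to make the alphabets large. Lemma~\ref{lma:similar} ensures that every lattice in the chain is as dense as $\Gamma$.

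\section{Proposed Lattice Packings}\label{sec:pack}

\subsection{Main Result}
Let $\mathcal{N}$ be the set of integers $N=63\cdot2^s$ for which $728\,\gamma_3(N)\le1.01N$. It is infinite: since $\ln2/\ln3$ is irrational, the ratio $728\cdot3^{s'}/(63\cdot2^s)$ lies in $[1,1.01]$ for infinitely many pairs of positive integers $(s,s')$.

\begin{theorem}\label{thm:main}
There is a polynomial-time family of lattices $\Lambda_n\subset\R^n$ such that
\begin{enumerate}
\item[i)] $\Delta(\Lambda_n)\ge2^{-1.283n}$ for all sufficiently large $n$,
\item[ii)] $\Delta(\Lambda_n)\ge2^{-1.247n}$ for all sufficiently large $n=24N$ with $N\in\mathcal{N}$.
\end{enumerate}
\end{theorem}

\subsection{Proof of the Main Result}
We begin with the constant $A$. Its terms for the primes up to $11$ add up to
\begin{equation}
\frac{15}{8}\ln2+\frac{\ln3}{12}+\frac{\ln5}{144}+\frac{\ln7}{720}+\frac{\ln11}{5040}<1.40556 .
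\end{equation}
The next term is $\ln13/55440<0.00005$. Since $p_{l+1}\le p_l^2$, each later term is at most $2/13$ times its predecessor. Therefore $A<A_0$, where $A_0=1.4057$.

We next bound $G(N)$. By \eqref{eqn:gamma}, the primes from $5$ on contribute at most
\begin{equation}
\frac{5\ln5}{15624}+\frac{7\ln7}{117648}+1.001\int_{10}^\infty\frac{\ln x}{x^5}\,\mathrm{d}x<0.0007 .
\end{equation}
Applying \eqref{eqn:gamma} at the primes $2$ and $3$ as well, we get for all large $N$
\begin{equation}\label{eqn:Gall}
G(N)<\frac{8\ln2}{63}+\frac{6\ln3}{728}+0.0007<0.0978 .
\end{equation}
If $N\in\mathcal{N}$, then $\gamma_2(N)=N/63$ and $\gamma_3(N)\le1.01N/728$, so that
\begin{equation}\label{eqn:Gspecial}
G(N)<\frac{4\ln2}{63}+\frac{2.02\ln3}{728}+0.0007<0.0478 .
\end{equation}

Given a large $n$, write $n=24N+k$ with $0\le k<24$, and set
\begin{equation}\label{eqn:family}
d=\lfloor N/A_0\rfloor,\qquad\Lambda_n=\Lambda(N,d)\times2\sqrt d\,\Z^k,
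\end{equation}
where the product is orthogonal. By Theorem~\ref{thm:lattice}, this is a polynomial-time family with $\mu(\Lambda_n)\ge4d$. The second factor multiplies the covolume by $n^{O(1)}$. As $dA/N\le1$, \eqref{eqn:vol} gives
\begin{equation}\label{eqn:volfinal}
\Vol(\Lambda_n)^{2/n}\le(1+o(1))\,e^{1+G(N)} .
\end{equation}
Substituting into \eqref{eqn:density}, one has
\begin{equation}
\Delta(\Lambda_n)^{2/n}\ge(1-o(1))\,\frac{2\pi e}{24N}\cdot\frac{N}{A_0}\cdot e^{-1-G(N)}=(1-o(1))\,\frac{\pi}{12A_0}\,e^{-G(N)} .
\end{equation}
Equivalently,
\begin{equation}\label{eqn:exponent}
E(\Lambda_n)\le\frac{\ln(12A_0/\pi)+G(N)}{2\ln2}+o(1).
\end{equation}
Here $\ln(12A_0/\pi)<1.68072$ and $2\ln2>1.38629$. The fraction in \eqref{eqn:exponent} is thus less than $1.28295$ under \eqref{eqn:Gall}, and less than $1.2469$ under \eqref{eqn:Gspecial}. This proves Theorem~\ref{thm:main}.

\section{Proposed Multistage Decoder}\label{sec:dec}
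As in \cite{HNT}, the levels can be decoded one after another. To handle worst-case errors, we apply Forney's generalized minimum distance rule \cite{forney} at each level; its use with Euclidean distance goes back at least to \cite{FV}. The received vector is given by rational coordinates in a basis of the lattice.

\begin{theorem}\label{thm:dec}
Let $\Lambda_n$ and $d$ be as in \eqref{eqn:family}. A deterministic polynomial-time algorithm recovers any $\bx\in\Lambda_n$ from $\by=\bx+\bz$ whenever $\|\bz\|<\sqrt d$. For all large $n$, this radius is at least $0.099\sqrt n\,\Vol(\Lambda_n)^{1/n}$.
\end{theorem}
\begin{IEEEproof}
The factor $2\sqrt d\,\Z^k$ is decoded by rounding, so it suffices to treat $\Lambda=\Lambda(N,d)$. At stage $l\le L$, we assume that $\bx\in\Lambda\cap\Gamma_l^N$, which is true for $l=1$. Let $\bc=\sigma_l(\bx)\in C^l$.

For each block $j$, the decoder finds a point $\hat\bx_j\in\Gamma_l$ nearest to $\by_j$. This takes polynomial time because the dimension is $24$ \cite{kannan}. Put
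\begin{equation}
\hat c_j=\sigma_l(\hat\bx_j),\qquad\rho_j=\|\by_j-\hat\bx_j\|,\qquad w_j=\min\{1,\rho_j^2/t_l\}.
\end{equation}
One always has $\|\bz_j\|^2\ge\rho_j^2\ge t_lw_j$. If $\hat c_j\ne c_j$, then $\|\hat\bx_j-\bx_j\|\ge2\sqrt{t_l}$, and hence
\begin{equation}
\|\bz_j\|^2\ge\max\{\rho_j,\,2\sqrt{t_l}-\rho_j\}^2\ge t_l(2-\sqrt{w_j})^2\ge t_l(2-w_j).
\end{equation}
For a word $\bc'$, define
\begin{equation}
\Phi(\bc')=\sum_{j:\,c'_j=\hat c_j}w_j+\sum_{j:\,c'_j\ne\hat c_j}(2-w_j).
\end{equation}
The two bounds on $\|\bz_j\|^2$ give $\Phi(\bc)\le\|\bz\|^2/t_l<d_l$. Each position where $\bc'$ differs from $\bc$ contributes at least $2$ to $\Phi(\bc)+\Phi(\bc')$. Therefore $\bc$ is the only codeword with $\Phi<d_l$.

For $\theta\in(0,1)$, erase the symbols $\hat c_j$ with $w_j>\theta$. Let $\epsilon$ be the number of erasures and $\tau$ the number of remaining errors. The average of $2\tau+\epsilon$ over $\theta$ equals $\Phi(\bc)$, so $2\tau+\epsilon<d_l$ for some $\theta$. There are at most $N+1$ such erasure patterns. The decoder runs the algorithm of Lemma~\ref{lma:AG} on each of them and keeps the codeword with $\Phi<d_l$, which is $\bc$.

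It then computes $\bx'\in\Lambda\cap\Gamma_l^N$ with $\sigma_l(\bx')=\bc$, by linear algebra as in the proof of \eqref{eqn:level}, and subtracts $\bx'$ from $\by$. The error $\bz$ is unchanged and $\bx-\bx'\in\Lambda\cap\Gamma_{l+1}^N$, so the next stage can begin. After stage $L$, each block satisfies $\|\bz_j\|^2<d\le\mu(\Gamma_{L+1})/4$. The remaining vector is thus found by taking the nearest point of $\Gamma_{L+1}$ in each block.

Finally, by \eqref{eqn:Gall} and \eqref{eqn:volfinal}, $d/(n\Vol(\Lambda_n)^{2/n})\ge(1-o(1))/(24A_0e^{1.0978})$, which exceeds $0.099^2$ for large $n$.
\end{IEEEproof}

\section{Numerical Results}\label{sec:num}
The analysis applies equally to other multiplicities of $2$ and $3$ in \eqref{eqn:seq}. Repeating a small prime lowers $A$ but raises $G(N)$. The table shows this tradeoff for $N\in\mathcal{N}$, with rounded values. Its first row uses no nesting at all and already matches the non-lattice exponent of \cite{LT} to two decimal places.

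\begin{center}
\begin{tabular}{lccc}
\hline
Primes & $A$ & Bound on $G(N)$ & Exponent\\
\hline
$2,3,5,7,\ldots$ & $1.588$ & $0.013$ & $1.310$\\
$2,2,3,5,7,\ldots$ & $1.487$ & $0.024$ & $1.271$\\
$2,2,2,2,3,3,5,7,\ldots$ & $1.406$ & $0.048$ & $1.247$\\
\hline
\end{tabular}
\end{center}

\begin{remark}\label{rmk:limit}
Further tuning can gain little. Every prime satisfies $\ln p\ge2\ln2\,(1-1/p)$. For any sequence of primes, one therefore has $A\ge2\ln2\sum_l(1/t_l-1/t_{l+1})=2\ln2$. Even with $G(N)=0$, the bound \eqref{eqn:exponent} could not go below $\frac12\log_2(24\ln2/\pi)\approx1.202$.
\end{remark}

\section{Conclusions}\label{sec:concl}
A product construction over the Leech lattice has been shown to give polynomial-time lattice packings with density exponent at most $1.247$ in infinitely many dimensions and at most $1.283$ in all large dimensions. These lattices are denser than the earlier polynomial-time packings, lattice or not, and they admit efficient multistage decoding. Whether the exponent $1$ can be reached in polynomial time remains open. By Remark~\ref{rmk:limit}, it cannot be reached by changing only the primes in the present analysis.

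\appendices
\section{Proof of Lemma~\ref{lma:AG}}\label{apx:AG}
Let $\ell=p^6$. Consider the tower $T_1=\F_{\ell^2}(x_1)$, $T_{m+1}=T_m(x_{m+1})$, defined by
\begin{equation}
x_{m+1}^\ell+x_{m+1}=\frac{x_m^\ell}{x_m^{\ell-1}+1}.
\end{equation}
We write $\mathcal{L}(\cdot)$ for Riemann--Roch spaces and use three published results.
\begin{enumerate}
\item (Garcia and Stichtenoth \cite{GS}.) The field $T_m$ has genus less than $\ell^m$ and degree $\ell^{m-1}$ over $T_1$. The pole of $x_1$ is totally ramified; let $P_\infty$ be the place above it. The $\ell^2-\ell$ places $x_1=a$ with $a^\ell+a\ne0$ split completely, giving $N'=(\ell-1)\ell^m$ rational places. For $m\ge2$, the extension $T_m/T_{m-1}$ is Galois, and its group consists of the $\ell$ translations $x_m\mapsto x_m+b$ with $b^\ell+b=0$.
\item (Shum \textit{et al.} \cite{shum}.) A generator matrix of the code obtained by evaluating $\mathcal{L}(uP_\infty)$ at these $N'$ places can be computed deterministically with $(N')^{O(1)}$ field operations.
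\item (Feng and Rao \cite{FR}, in the form for evaluation codes in \cite{GMR}.) Let $P$ be a rational place of a function field of genus $g$, and evaluate $\mathcal{L}(uP)$ at $\nu>u$ other rational places. Suppose one is given, for each pole number $a\le\nu+2g$ at $P$, the evaluation vector of a function in $\mathcal{L}(aP)\setminus\mathcal{L}((a-1)P)$. Then majority voting corrects $\tau$ errors in polynomial time whenever $2\tau<\nu-u$.
\end{enumerate}

The lengths $N'$ are a factor $\ell$ apart, which is too coarse. We therefore pass to intermediate fields, a device used by Ballet \cite{ballet}. Write $\gamma_p(N)=p^s$. Since $N\ge\ell^2$, one has $s\geq7$. Let $m=\lceil s/6\rceil\ge2$, let $V$ be a group of translations of order $p^{6m-s}$, and let $F\supseteq T_{m-1}$ be its fixed field in $T_m$. By the Riemann--Hurwitz formula, the genus $g$ of $F$ satisfies $|V|(g-1)<\ell^m$. Hence $g\le p^s$.

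The $V$-orbits of the $N'$ places correspond to $(\ell-1)p^s\ge N$ rational places of $F$. Choose $N$ of them, and let $P$ be the place of $F$ below $P_\infty$. For $0\le u<N$, let $E_u$ be the code obtained by evaluating $\mathcal{L}(uP)$ at the chosen places. A nonzero function in this space has at most $u$ zeros. So $E_u$ has distance at least $N-u$, and by Riemann--Roch its dimension is at least $u+1-g$. The codes $C_p(D)=E_{N-D}$ thus have the stated parameters and are nested.

To compute $E_u$, note that $\mathcal{L}(uP)$ consists of the $V$-invariant elements of $\mathcal{L}(u|V|P_\infty)$. The latter space is stable under $V$, and evaluation is injective on it because $u|V|<N'$. A function in it is therefore invariant exactly when its evaluation vector is constant on the $V$-orbits. Since $N'<\ell N\le N^{3/2}$, fact 2) and linear algebra give $E_u$ in time $N^{O(1)}$.

For decoding, we need the vectors in fact 3). An integer $0\le a<N$ is a pole number exactly when $E_a\ne E_{a-1}$, where $E_{-1}=0$, and then any vector of $E_a\setminus E_{a-1}$ will do. Now let $N\le a\le N+2g$. By \eqref{eqn:gamma}, $g<2N/63$, so $\lfloor a/2\rfloor$ and $\lceil a/2\rceil$ lie in $[2g,N)$ and are pole numbers. The coordinatewise product of their vectors serves for $a$. Given $\epsilon$ erasures, we delete those positions and apply fact 3) with $\nu=N-\epsilon$ and $u=N-D$. This corrects $\tau$ errors whenever $2\tau<D-\epsilon$.

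\section{Proof of Lemma~\ref{lma:local}}\label{apx:local}
Choose an $\F_p$-basis of $M/\phi M$ that contains an $\F_p$-basis of each $C_i$, and lift it to a set $\mathcal{B}$ of $12N$ vectors in $M$. For $\bb\in\mathcal{B}$, let $v(\bb)$ be the least $i$ such that $\bb\bmod\phi M$ lies in $C_i$, with $v(\bb)=h$ if there is no such $i$. The ring $R=\Z+\Z\phi$ is commutative and contains $\bar\phi$. Define
\begin{equation}
K=\phi^hM+\sum_{\bb\in\mathcal{B}}\phi^{v(\bb)}R\,\bb .
\end{equation}
This formula gives generators of $K$ in polynomial time.

Multiplication by $\phi^i$ is an isomorphism from $M/\phi M$ to $\phi^iM/\phi^{i+1}M$. Hence every $\bx\in M$ has a unique expansion
\begin{equation}\label{eqn:digits}
\bx\equiv\sum_{i=0}^{h-1}\sum_{\bb\in\mathcal{B}}u_{i,\bb}\,\phi^i\bb\pmod{\phi^hM},\qquad u_{i,\bb}\in\{0,\ldots,p-1\}.
\end{equation}
Since $p=\phi\bar\phi\in\phi R$, every element of $R$ has the form $u+\phi r$ with $u\in\{0,\ldots,p-1\}$ and $r\in R$. Applying this repeatedly to the coefficients of a vector of $K$ produces an expansion \eqref{eqn:digits} in which $u_{i,\bb}=0$ for all $i<v(\bb)$. Conversely, every vector with such an expansion lies in $K$.

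For each $i$, exactly $12r_i$ vectors $\bb$ have $v(\bb)>i$. Counting expansions gives i). A vector $\bx$ lies in $\phi^iM$ exactly when its digits of order below $i$ vanish, and then $\phi^{-i}\bx\equiv\sum_{\bb}u_{i,\bb}\bb\pmod{\phi M}$. As $\bx$ ranges over $K\cap\phi^iM$, the digits $u_{i,\bb}$ are arbitrary for $v(\bb)\le i$ and zero otherwise. The image is therefore $C_i$, which is ii).

\end{document}
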